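# Disk potentials of cluster Fano manifolds and homological mirror symmetry for flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a monotone Lagrangian torus to each seed of a Fano compactification of a cluster variety and compute its disk potential. Under hypotheses that hold for all flag varieties, it is the Gross–Hacking–Keel–Kontsevich superpotential. For every flag variety $G/P$, of any Lie type, it is Rietsch's superpotential. We deduce homological mirror symmetry for $G/B$ with a general B-field. More generally, we prove it for $G/P\times G/B$ with an arbitrary B-field on the first factor and a general one on the second.

## 1. Introduction

Let $L$ be a monotone Lagrangian torus in a Fano manifold $X$, with its Lie group spin structure. For $\beta\in H_2(X,L)$ of Maslov index two, let $n_\beta$ be the signed number of pseudoholomorphic disks of class $\beta$ through a generic point of $L$. If $L$ misses a divisor $D$ with components $D_a$, its *disk potential* is
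$$W_L=\sum_\beta n_\beta\,Y^{\partial\beta}\prod_a\tau_a^{\beta\cdot D_a}.$$
Mirror symmetry predicts that $W_L$ is the mirror superpotential of $X$ on a torus chart [Au]. For $G/P$, Rietsch [Ri] constructed a superpotential from the Langlands dual group. For compactified cluster varieties, Gross, Hacking, Keel and Kontsevich [GHKK] constructed one from theta functions, and conjectured that it counts disks.

### Previous results

For flag varieties, disk potentials have been computed in the following cases, mostly by toric degeneration:

- Gelfand–Zeitlin tori in type A [NNU];
- all seeds of $\mathrm{Gr}(2,n)$ [NU];
- some further seeds in type A, whose degenerations have small resolutions [Ca2, CKLP];
- Gelfand–Zeitlin tori in quadrics [K1, K2].

Kim [K2] related disks in a variety to disks in its GIT quotient, with a view to isotropic flag varieties. He then proved the conjecture of [GHKK] for a class of seeds of the basic affine space of $SL_n$ [K3]. Cho, Kim, Kim and Park [CKKP] constructed tori for all seeds of $G/B$ and distinguished infinitely many, without computing their potentials. For del Pezzo surfaces see [PT, VW].

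On the closed-string side, Chow [Ch] proved Rietsch's mirror conjecture, extending [LT]. Theta functions are related to rational curves and quantum periods in [KY, Jo]. Homological mirror symmetry is known for special flag varieties, such as projective spaces, quadrics, $\mathrm{Gr}(k,p)$ with $p$ prime and certain $\mathrm{Gr}(2,n)$ [Sh, Ca1, Ca2].

### New results

A *cluster Fano manifold* is a smooth projective Fano variety $X$ of dimension $n$, with an affine open subset $U=X\setminus D$, satisfying two conditions.

**(C1)** $\mathcal O(U)$ is the upper cluster algebra, with frozen variables inverted, of a seed $(A_1,\dots,A_n;(b_{ik}))$. The extended exchange matrix has full rank, and the seed has a reddening sequence.

**(C2)** The form $\Omega=\bigwedge_i d\log A_i$ has a pole along each component $D_a$ of $D$.

The exchange matrix may be skew-symmetrizable. Put $v_a=\operatorname{ord}_{D_a}$, and put $\eta_k=\prod_iA_i^{b_{ik}}$ for mutable $k$. A seed is *optimized* for $D_a$ if $v_a(\eta_k)\ge0$ for all mutable $k$.

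**Theorem A.** *Each seed $s$ of a cluster Fano manifold determines a Hamiltonian isotopy class of monotone Lagrangian tori $L_s$.*

1. *The potentials $W_{L_s}$ are related by cluster mutations. They are the restrictions of one regular function $W$ on the Langlands dual cluster variety $U^\vee$.*

*Suppose also that the exchange matrix is skew-symmetric, or that each $D_a$ has an optimized seed. Then:*

2. *$W=\sum_a\tau_a\vartheta_{v_a}$, the superpotential of [GHKK].*
3. *Each $L_s$ is non-displaceable. Only finitely many clusters give tori in any one orbit of $\operatorname{Symp}(X)$.*

Now let $G$ be simple and simply connected. Let $P\supset B$ be parabolic with Weyl group $\mathcal W_P$, and let $w$ be the shortest element of $w_0\mathcal W_P$. Fix pinnings of $G$ and of its Langlands dual $\check G$. In either group:

- $x_i(c)$ and $x_i^-(c)$ are the simple root subgroups;
- $\bar s_i$ is the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and $\bar v$ is the resulting lift of a Weyl group element $v$;
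- $\chi_i$ is the additive character of the maximal unipotent subgroup with $\chi_i(x_j(c))=\delta_{ij}c$, and $\chi=\sum\chi_i$.

Define $a^*$ by $\alpha_{a^*}=-w_0\alpha_a$. A *B-field* on $G/P$ is a class $q\in H^2(G/P;\mathbb C^*)=\check T^{\mathcal W_P}$. Its value on the $j$-th Schubert curve is $q_j=\alpha_j^\vee(q)$. Rietsch's mirror is
$$Z_P(q)=\check B_-\cap\check N\,q\,\overline{w^{-1}}\,\check N,\qquad F_P\big(u\,q\,\overline{w^{-1}}\,u'\big)=\chi(u)+\chi(u').$$

**Theorem B.** *Every $G/P$ is a cluster Fano manifold to which all of Theorem A applies. The potentials of the tori $L_s$, twisted by $q$, are the restrictions of $F_P$ to the cluster charts of $Z_P(q)$. For the seed of a reduced word $(i_1,\dots,i_n)$ of $w$,*
$$W_{L_s}=\sum_{k=1}^ny_k+\sum_{a:\,s_aw<w}q_{a^*}\,\frac{\Delta_{\check\omega_a,\,w^{-1}s_a\check\omega_a}(u)}{\Delta_{\check\omega_a,\,w^{-1}\check\omega_a}(u)},\qquad u=x_{i_1}(y_1)\cdots x_{i_n}(y_n)\in\check N .$$

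Here $\Delta_{\check\omega,v\check\omega}(u)$ is the coefficient of $e$ in $u\bar ve$, where $e$ is a highest weight vector of weight $\check\omega$. For example, the adjoint variety of $G_2$ contains a torus with potential
$$y_1+\dots+y_5+q\,\frac{y_1y_2(y_3+y_5)^2+(y_1+y_3)y_4y_5^2}{y_1y_2y_3^2y_4y_5}.$$

Write $\mathcal F_\lambda$ for the split-closed monotone Fukaya category over $\mathbb C$ with curvature $\lambda$ [Sh]. Write $\mathrm{MF}$ for the split-closed category of matrix factorizations.

**Theorem C.** *Let $P$ be any parabolic subgroup and $q$ any B-field on $G/P$, possibly trivial. For $q'$ in a dense Zariski open subset of $H^2(G/B;\mathbb C^*)$, and for all $\lambda$,*
$$\mathcal F_\lambda(G/P\times G/B;\,q,q')\;\simeq\;\mathrm{MF}\big(Z_P(q)\times Z_B(q'),\,F_P+F_B-\lambda\big).$$
*These categories are split-generated by objects supported on a single torus. Taking $P=G$ gives homological mirror symmetry for $G/B$ with a general B-field, in every Lie type.*

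For general $q'$ the function $F_B$ is Morse [Ko, Ch]. The right side therefore consists of copies of the whole mirror category of $G/P$, stabilized by a nondegenerate quadratic form. We do not assume that $QH^*(G/P)$ is semisimple.

We do not prove mirror symmetry for a general $G/P$ without the extra factor. The tori $L_s\subset G/P$ cannot suffice for that: already for $\mathrm{Gr}(2,4)$, some critical points of $F_P$ lie in no cluster chart [Ca2]. The extra factor lets us move all of them into one chart.

Our method uses no toric degeneration. We keep the complex structure of $X$ and the explicit tori $\{|A_i|=r_i\}$, and we vary the Kähler form. Regular functions on $U$ then control the disks through the argument principle.

## 2. Cluster preliminaries

Let $b_k=(b_{ik})_i\in\mathbb Z^n$. A seed $s$ gives the open torus $T_s=\{\prod A_i\ne0\}\subset U$, and a dual torus with coordinates $Y_1,\dots,Y_n$. Mutation at $k$ is given by
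$$A_kA_k'=(1+\eta_k)\prod_iA_i^{[-b_{ik}]_+},\qquad Y_k'=Y_k^{-1},\qquad Y_i'=Y_iY_k^{[b_{ik}]_+}(1+Y_k)^{-b_{ik}}\quad(i\ne k).\tag{2.1}$$
The dual tori glue to $U^\vee$. Up to sign conventions, this is the mirror in [GHKK].

A *toric valuation* of $U$ is one of the form $\sum c_gA^g\mapsto\min_{c_g\ne0}\langle g,m\rangle$, with $m\in\mathbb Z^n$. The nonzero ones are exactly the positive multiples of the divisorial valuations along which $\Omega$ has a pole, and such a pole is always simple [GHK, §1]. So the notion does not depend on the seed. The same applies to $U^\vee$.

In particular, $v_a$ is toric, with primitive weight $m^a=(v_a(A_i))_i$. Near the generic point of $D_a$, the variety $X$ agrees with the toric variety $\mathbb C\times(\mathbb C^*)^{n-1}$ of the ray $m^a$.

Every divisor of $U$ meets a cluster torus, since deleting a divisor from a smooth affine variety enlarges its ring of functions. Hence $\Omega$ is a volume form on $U$, and $D\in|-K_X|$.

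A function on $T_s$ is *pointed at $g$* if it is $A^g$ times a polynomial in the $\eta_k$ with constant term $1$. A function on the dual torus is *pointed at $m$* if it is $Y^m$ times such a polynomial in the mutable $Y_k$. We use two known results.

**(T1)** [GHKK, Theorem 0.3, Proposition 0.14, §7] Under (C1), $\mathcal O(U)$ has a basis $\{\theta_g\}$ indexed by the toric valuations of $U^\vee$. Likewise, $\mathcal O(U^\vee)$ has a basis $\{\vartheta_v\}$ indexed by those of $U$. In every seed, $\theta_g$ is pointed at $(g(Y_i))_i$ and $\vartheta_v$ is pointed at $(v(A_i))_i$, with nonnegative coefficients. Any regular function that is a monomial in some seed belongs to the basis.

For $v\neq0$, the function $\vartheta_v$ has no constant term. Indeed, a broken line that has just bent still has exponent transverse to the wall.

**(T2)** [CMMM, Theorem 1.1] In the skew-symmetric case, $v(\theta_g)=g(\vartheta_v)$. Moreover, on either side, the toric valuation of a linear combination of basis elements is the minimum of their valuations.

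## 3. The tori

Normalize $dd^c=\frac i{2\pi}\partial\bar\partial$. An *admissible potential* is a function $\phi=-\log\|s_D\|^2$ on $U$, where $s_D$ is the canonical section of $\mathcal O(D)$ and the metric is smooth with positive curvature. Thus $dd^c\phi$ extends to a Kähler form on $X$ in the class $c_1(X)$.

Let $V\subset U$ be open. An embedded $n$-torus $L\subset V$ is *exact in $V$* if $d^c\rho|_L$ is exact for some strictly plurisubharmonic (psh) function $\rho$ on $V$. It is *admissible* if $\rho$ can be taken to be an admissible potential.

Let $\mathbb S=\{|A_i|=1\}$. All our tori will be isotopic, through totally real tori in $U$, to translates of $\mathbb S$. The phase of $\Omega$ on such a torus lifts to $\mathbb R$, so the Maslov index is $\mu(\beta)=2\beta\cdot D$. For an admissible torus, the Poincaré–Lelong formula shows that $\beta$ has area $\beta\cdot D$. Hence our admissible tori are monotone.

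**Lemma 3.1.** *Exactness in $V$ and admissibility are $C^\infty$-open conditions. A connected family of admissible tori determines one Hamiltonian isotopy class, and the numbers $n_\beta$ and $\beta\cdot D_a$ are constant in the family.*

*Proof.* If $L'$ is close to $L$, then $d^c\rho|_{L'}$ is an exact form plus a small form $\alpha$. Since $L'$ is totally real, there is a small function $h$, supported near $L'$ and zero on $L'$, with $d^ch|_{L'}=\alpha$. Replacing $\rho$ by $\rho-h$ proves openness.

The potentials for which a given torus is exact form a convex set. A partition of unity therefore gives a smooth path of potentials along any smooth path of admissible tori. Moser's argument turns this into an isotopy of monotone Lagrangians for a fixed form. Since $X$ is simply connected, this isotopy has zero flux, and the Moser identification is unique up to Hamiltonian isotopy. The $n_\beta$ are invariant by monotonicity, and the $\beta\cdot D_a$ because the tori stay in $U$. ∎

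The next lemma adapts an idea of Witt Nyström [WN].

**Lemma 3.2.** *Let $V\subset U$ be an affine open set, $f:V\to\mathbb C^p$ a closed embedding, and $\sigma_j$ a sequence of automorphisms of $V$. Suppose that, for a fixed $\ell$, there are $f_j\in H^0(X,\ell D)^p$ with $f_j\circ\sigma_j\to f$ locally uniformly. Let $C\subset V$ be compact.*

*Then the following holds for all large $j$. For every strictly psh $\rho$ on $V$, there is an admissible $\phi$ with $\phi\circ\sigma_j=c+\epsilon\rho$ near $C$, for some constants $c$ and $\epsilon>0$. In particular, $\sigma_jL$ is admissible whenever $L\subset C$ is exact in $V$.*

*Proof.* We may assume that $\ell D$ is very ample. Let $h$ be a basis of its sections. The function $\psi=\ell^{-1}\log(1+|f|^2)$ is proper and strictly psh on $V$. Choose $c$ with $C\subset\{\psi<c-1\}$, and a compactly supported cutoff $\varkappa$ equal to $1$ on $\{\psi\le c+2\}$.

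For $\delta_j>0$, the potential
$$\phi_j=\ell^{-1}\log\big(1+|f_j|^2+\delta_j|h|^2\big)$$
is admissible. If $\delta_j\to0$ fast enough, then $\phi_j\circ\sigma_j\to\psi$ in $C^2$ on the support of $\varkappa$. For large $j$, we can therefore replace $\phi_j\circ\sigma_j$ by $\varkappa\psi+(1-\varkappa)\phi_j\circ\sigma_j$ and keep it strictly psh.

Now choose $\epsilon$ with $|\epsilon\rho|<1/4$ on $\{\psi\le c+2\}$. On that set, replace $\psi$ by a regularized maximum of $\psi$ and $c+\epsilon\rho$. ∎

**Definition of $L_s$.** The torus $\mathbb S$ is exact in $T_s$, using $\rho=\sum(\log|A_i|)^2$. Fix a small connected $C^\infty$-neighbourhood $\mathcal N$ of $\mathbb S$, consisting of tori that are exact in $T_s$ and lie in a fixed compact set.

Let $\sigma_r$ be translation by $r\in\mathbb R_{>0}^n$. Since $\theta_{-e_i}$ is pointed at $-e_i$,
$$(A_i/r_i,\ r_i\theta_{-e_i})_i\circ\sigma_r\longrightarrow(A_i,A_i^{-1})_i\qquad\text{as }\max_k\eta_k(r)\to0 .$$
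By Lemma 3.2, there is $\epsilon_s>0$ such that all the tori
$$rL,\qquad L\in\mathcal N,\quad\max_k\eta_k(r)<\epsilon_s,\tag{3.1}$$
are admissible. This family is connected, and it is nonempty because the $b_k$ are independent. We let $L_s$ be its Hamiltonian isotopy class. The winding numbers of the $A_i$ identify $H_1(L_s)$ with $\mathbb Z^n$.

## 4. Disks and regular functions

Let $L$ be a torus in (3.1). Rational curves of anticanonical degree one are not free, so they lie in a proper subvariety of $X$. Since $L$ is Zariski dense, a general point $p\in L$ avoids them.

Let generic almost complex structures converge to the integrable one. Maslov index two disks have minimal area, so those through $p$ converge without bubbling. This has two consequences.

- If $n_\beta\ne0$, then some holomorphic disk of class $\beta$ passes through $p$.
- If all such disks are regular, with submersive evaluation, then $n_\beta$ is their signed count.

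In particular, if $n_\beta\neq0$, then the integers $\beta\cdot D_a$ are nonnegative and sum to $1$. Hence
$$W_{L_s}=\sum_a\tau_aW_a(Y).$$

**Lemma 4.1.**

1. *If $f\in\mathcal O(U)$ is pointed at $g$, then every exponent $m$ of $W_a$ satisfies $\langle g,m\rangle\ge v_a(f)$.*
2. *$W_a$ is pointed at $m^a$.*
3. *$W_a$ has no constant term.*

*Proof.* (1) Take $L=r\mathbb S$, with the $\eta_k(r)$ so small that $f/A^g$ is close to $1$ on $L$. Let $\beta$ contribute to the coefficient of $Y^m$ in $W_a$, and represent it by a holomorphic disk. The winding number of $f$ on its boundary is $\langle g,m\rangle$. This equals $\beta\cdot\operatorname{div}f$, which is at least $v_a(f)$ by positivity of intersections.

(2) Apply (1) to the $A_i$ and to the inverses of the frozen variables. This shows that every exponent lies in $m^a+\sum_{k\text{ mutable}}\mathbb Ne_k$. It remains to find the coefficient of $Y^{m^a}$.

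Let $u$ be a holomorphic disk with boundary on $r\mathbb S$ and boundary class $m^a$, meeting $D$ once, on $D_a$. Normalize so that $u(0)\in D_a$ and $u(1)=p$. Equality holds in (1) for each $A_i$. So $z^{-m_i^a}A_i(u(z))$ has no zeros or poles. It has constant modulus on the boundary, and is therefore constant. Thus $u(z)=p\,z^{m^a}$.

Conversely, for general $p$ this disk lies in the region where $X$ agrees with $\mathbb C\times(\mathbb C^*)^{n-1}$. There it is the standard disk on a product torus, which is regular and counts $+1$ [CO].

(3) This is a standard argument. Suppose $\partial\beta=0$, and take a generic almost complex structure. The boundary of each disk lifts to a loop in the universal cover $\mathbb R^n$ of $L$. Move the boundary marked point linearly to the centre of the smallest coordinate box containing that loop. This homotopes the evaluation map to one that factors through the $(n-1)$-dimensional space of unmarked disks.

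The only noncompactness occurs when the loop shrinks to a point on a sphere of Chern number one. So the homotopy is proper over a neighbourhood of a generic point of $L$, and the degree is zero. ∎

## 5. Wall-crossing: proof of Theorem A(1)

Let $s'$ be the mutation of $s$ at $k$. We place $L_s$ and $L_{s'}$ in one standard local model. We then use the Floer-theoretic argument of Seidel [Se] and Pascaleff–Tonkonog [PT].

**Step 1: the local model.** Let $V=\{A_i\ne0\text{ for all }i\ne k\}\subset U$. Its coordinate ring contains $\mathbb C[A_k,A_k',A_i^{\pm1}]$ and lies in the intersection of the Laurent rings of $s$ and $s'$. These two bounds are equal [BFZ, Lemma 4.1].

Put $x=A_k$ and $x'=(1+\eta_k)/A_k$. After a monomial change of the other coordinates, $\eta_k=\omega^d$ with $d\geq1$, and
$$V=\{xx'=1+\omega^d,\ \omega\ne0\}\times(\mathbb C^*)^{n-2}.$$

Choose $\kappa\in\mathbb Z^n$ with $\langle b_k,\kappa\rangle=0$ and $\langle b_j,\kappa\rangle>0$ for mutable $j\ne k$. Translation by $t^\kappa$ extends to an automorphism $\sigma_t$ of $V$, which rescales $A_k$, $A_k'$ and the $A_i$.

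For $i\ne k$, the valuation $-e_i$ of $U^\vee$ has the same coordinates in $s$ and $s'$. By (T1),
$$A_i\theta_{-e_i}=Q(\eta)=Q'(\eta')$$
for polynomials $Q,Q'$ with constant term $1$. Here $\eta_k'=\eta_k^{-1}$, and for $j\neq k$ the ratio $\eta_j'/\eta_j$ is a function of $\eta_k$. Set $\eta_j=0$ for all $j\ne k$. The result is a polynomial both in $\eta_k$ and in $\eta_k^{-1}$, so it equals $1$.

Thus $A_i\theta_{-e_i}-1$ is a sum of regular functions on $V$ of positive $\sigma_t$-weight. Suitable scalar multiples of $A_k,A_k',A_i,\theta_{-e_i}$, composed with $\sigma_t$, therefore converge as $t\to0$ to the closed embedding $(A_k,A_k',A_i,A_i^{-1})$. So Lemma 3.2 applies to $V$ and $\sigma_t$.

**Step 2: the two tori.** The variety $V$ is a $d$-fold cover of $M\times(\mathbb C^*)^{n-2}$, where
$$M=\{xx'=1+\eta,\ \eta\neq0\}.$$
On $M$ take $\rho_M=|x|^2+|x'|^2+(\log|\eta|)^2$. For an embedded loop $\gamma\subset\mathbb C^*\setminus\{-1\}$ winding once around $0$, put
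$$K_\gamma=\{|x|=|x'|,\ \eta\in\gamma\}.$$

The form $d^c\rho_M|_{K_\gamma}$ is pulled back from $\gamma$. So $K_\gamma$ becomes exact after a multiple of $\log|\eta|$ is added to $\rho_M$. The period of $d^c\rho_M$ takes both signs among loops not enclosing $-1$, and also among loops enclosing $-1$. We can therefore choose a loop $\gamma_0$ of the first kind and a loop $\gamma_1$ of the second kind with both tori exact for $\rho_M$ itself. These are the Chekanov and Clifford tori.

Let $L_\gamma\subset V$ be the preimage of $K_\gamma\times(S^1)^{n-2}$, and write $L_0,L_1$ for $L_{\gamma_0},L_{\gamma_1}$. Let $\rho$ be the sum of $\rho_M$ and the functions $(\log|\cdot|)^2$ of the last $n-2$ coordinates.

Deform $\gamma_0$ to the circle $|\eta|=\delta$, and $\gamma_1$ to the circle $|\eta|=1/\delta$, avoiding $-1$. All the tori along the way are exact in $V$.

On the first limiting torus, $|x|^2=|1+\eta|$. For small fixed $\delta$, it therefore lies in $r\mathcal N$ for some $r$ with $\eta_k(r)=\delta<\epsilon_s$. Applying $\sigma_t$ with $t$ small makes the other $\eta_j$ small too, which puts the torus in the family (3.1). The same holds for the second limiting torus and the seed $s'$, because $\eta_k'=1/\eta$.

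By Step 1, the images under $\sigma_t$ of both isotopies are admissible for small $t$. Hence $\sigma_tL_0$ represents $L_s$, and $\sigma_tL_1$ represents $L_{s'}$.

**Step 3: local Floer cohomology.** Identify $H_1(K_{\gamma_0})$ and $H_1(K_{\gamma_1})$ with $\mathbb Z^2$ by the winding numbers of $(x,\eta)$. We use Seidel's computation ([Se, Proposition 11.8]; see also [PT]):

> For $\alpha\ne-1$, give $K_{\gamma_0}$ the local system with holonomies $(\alpha,\alpha'(1+\alpha))$, and give $K_{\gamma_1}$ the one with holonomies $(\alpha,\alpha')$. Then their Floer cohomology in $M$ is nonzero.

The signs are those for Lie group spin structures. They are the signs that equate the two potentials in $\mathbb C^2\supset M$.

Floer cohomology stays nonzero after we multiply both tori by $(S^1)^{n-2}$ with equal local systems. It also stays nonzero on the cover $V$, because the complex downstairs is the invariant part of the complex upstairs.

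Use the winding numbers of the $A_i$ on both $L_0$ and $L_1$, and call the holonomies $Y$ and $\tilde Y$. We have shown that $HF_V((L_0,Y),(L_1,\tilde Y))\ne0$ whenever
$$Y^m=\tilde Y^m(1+\tilde Y_k)^{\langle b_k,m\rangle}\quad\text{for all }m.\tag{5.1}$$

**Step 4: comparison in $X$.** Make $L_0$ and $L_1$ transverse by a small Hamiltonian isotopy. Let $C$ be a regular sublevel set of $\rho$ containing both in its interior. Choose $\phi$ by Lemma 3.2, and suppress $\sigma_t$ from the notation. Both tori are then monotone for $dd^c\phi$.

Use almost complex structures equal to the integrable one outside a compact subset of $\operatorname{int}C$, and generic near the tori. This suffices for transversality, because all strips and disks pass through that region, as do all spheres through intersection points. Strips meet each $D_a$ nonnegatively.

Weight each strip $u$ by its holonomy and by $\prod\tau_a^{u\cdot D_a}$. The Floer operator in $X$ then has the form $\partial=\partial_0+\sum\tau_a\partial_a+\cdots$. Oh's identity [Oh] reads
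$$\partial^2=\pm\big(W_{L_0}(Y)-W_{L_1}(\tilde Y)\big)\,\mathrm{id}.$$

The term $\partial_0$ counts strips in $U$, and these stay in $C$. To see this, vary the level slightly so that the part $\Sigma$ of the strip outside $C$ has smooth boundary. Its area is $\int_{\partial\Sigma}d^c(\phi\circ u)$. This is nonpositive, because $\phi\circ u$ increases into $\Sigma$. So $\Sigma$ is empty.

Hence $H(\partial_0)=HF_V$, which is nonzero under (5.1). The coefficient of $\tau_a$ in $\partial^2$ is $\partial_0\partial_a+\partial_a\partial_0$. It is a scalar, and it acts by zero on $H(\partial_0)$, so it vanishes. Therefore $W_{L_0}(Y)=W_{L_1}(\tilde Y)$ under (5.1).

On $L_1$, the functions $1+\eta_k$ and $\eta_k$ have equal winding numbers. So $A_k'$ winds $\sum_i[b_{ik}]_+m_i-m_k$ times along the class $m$. The holonomy coordinates of $s'$ are thus $Y_k'=\tilde Y_k^{-1}$ and $Y_i'=\tilde Y_i\tilde Y_k^{[b_{ik}]_+}$. Together with (5.1), this gives (2.1). ∎

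Both potentials are Laurent polynomials, and $\langle b_k,e_k\rangle=0$. So (5.1) has the following consequence.

**Corollary 5.1.** *For $d>0$, the sum of the terms of $W_a$ with $\langle b_k,m\rangle=-d$ is divisible by $(1+Y_k)^d$.*

## 6. Proof of Theorem A(2) and A(3)

**Optimized seeds.** Suppose $s$ is optimized for $D_a$. Pointedness gives $v_a(\theta_g)=\langle g,m^a\rangle$ for all $g$. By Lemma 4.1(1) with $g=\pm e_i$, the only exponent of $W_a$ is $m^a$. So $W_a=Y^{m^a}$. This monomial is regular on $U^\vee$ by A(1), so it equals $\vartheta_{v_a}$. Note that the identity $v_a(\theta_g)=g(\vartheta_{v_a})$ holds in this case too.

**The skew-symmetric case.** By A(1) we may write $W_a=\sum c_v\vartheta_v$. Suppose $c_v\ne0$. By (T2) and Lemma 4.1(1),
$$v(\theta_g)=g(\vartheta_v)\ge g(W_a)\ge v_a(\theta_g)\qquad\text{for all }g.$$
Applying (T2) again gives $v(f)\ge v_a(f)$ for all $f\in\mathcal O(U)$.

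Let $H$ be a base-point-free divisor supported on $D$. Taking $f$ to be a general section of $\mathcal O(H)$ gives
$$v(H)\le v_a(H).\tag{6.1}$$

Suppose $v\neq0$, so that $v=d\operatorname{ord}_E$ for a divisor $E$ over $X$. Since $\Omega$ has a simple pole on $E$, the log discrepancy of $E$ over $X$ equals $\operatorname{ord}_E(D)$. With $H=\ell D$, inequality (6.1) gives $d\operatorname{ord}_E(D)\le1$. Exceptional divisors over a smooth variety have log discrepancy at least $2$. So $d=1$, and $E$ is a component $D_b$.

With $H=\ell D+D_b$ and $\ell\gg0$, inequality (6.1) now forces $b=a$. Thus $W_a=c\,\vartheta_{v_a}+c'$. Lemma 4.1(3) gives $c'=0$, and Lemma 4.1(2) gives $c=1$. This proves A(2).

**Non-displaceability.** Set all $\tau_a=1$. Then $W_{L_s}$ has nonnegative coefficients.

The origin lies in the interior of its Newton polytope. Otherwise some $g\ne0$ would satisfy $v_a(\theta_g)=g(\vartheta_{v_a})\ge0$ for all $a$, and $\theta_g$ would be a nonconstant regular function on $X$.

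Hence $W_{L_s}$ is proper on $\mathbb R_{>0}^n$ and has a critical point there. The corresponding local system has nonzero Floer cohomology [Sh, Proposition 4.2].

**Finiteness.** Since the origin is interior, for each mutable $k$ some exponent has $\langle b_k,m\rangle<0$. By Corollary 5.1, the primitive vector $e_k$ is then parallel to a difference of two exponents. Each $m^a$ is itself an exponent. So the set of exponents determines the data $((e_k),(m^a))$ up to finitely many choices.

A symplectomorphism between two of the tori identifies their sets of exponents. It therefore suffices to show that only finitely many clusters $s'$ have data isomorphic to those of a given $s$.

Under such an isomorphism, $A_k$ corresponds to $A_k'$ times a frozen monomial. This function has the same order as $A_k$ along every $D_a$. All these functions therefore lie in the finite-dimensional space $H^0(X,-\sum_am^a_kD_a)$. They belong to the theta basis, so there are finitely many. Distinct cluster variables do not differ by a frozen monomial, so only finitely many clusters occur. ∎

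## 7. Flag varieties

### 7.1. Coordinates attached to a word

Let $(i_1,\dots,i_n)$ be any word, not necessarily reduced. Write $k^-$ and $k^+$ for the previous and next positions of the letter $i_k$. A variable with a nonexistent index is read as $1$. Put $a_{lk}=\langle\alpha_{i_l}^\vee,\alpha_{i_k}\rangle$, and let $\Delta_i$ be the $i$-th principal minor. For $z\in\mathbb C^n$, set
$$g_k=x_{i_1}(z_1)\bar s_{i_1}\cdots x_{i_k}(z_k)\bar s_{i_k},\qquad A_k=\Delta_{i_k}(g_k),$$
$$\zeta_k=A_k/A_{k^-},\qquad t_k=\zeta_k^{-1}\prod_{l<k}\zeta_l^{-a_{lk}}.\tag{7.1}$$

**Lemma 7.1.**

1. *The set $T=\{g_k\in B_-B\text{ for all }k\}$ is a torus with coordinates $\zeta_k$. On it, $g_k\in x^-_{i_1}(t_1)\cdots x^-_{i_k}(t_k)B$.*
2. *Every $\zeta$-monomial of $z_k-\zeta_k$ has a negative exponent. Every nonzero polynomial in $z$ has a $\zeta$-monomial with no negative exponent.*
3. *The $A_k$ are pairwise non-proportional irreducible polynomials in $z$.*

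*Proof.* (1) We have $x_i(\zeta)\bar s_i=x_i^-(1/\zeta)\,\alpha_i^\vee(\zeta)\,x_i(-1/\zeta)$. Also $\bar s_i$ normalizes $\ker\chi_i\subset N$. Starting from $\nu_0=1$, we can therefore define $\nu_k\in N$ by
$$z_k=\zeta_k-\chi_{i_k}(\nu_{k-1}),\qquad\nu_{k-1}x_{i_k}(z_k)\bar s_{i_k}=x_{i_k}^-(1/\zeta_k)\,\alpha_{i_k}^\vee(\zeta_k)\,\nu_k .$$
This step is possible exactly when $\zeta_k\ne0$; if $\zeta_k=0$, then $g_k\in B_-s_{i_k}B$. By induction,
$$g_k=x^-_{i_1}(t_1)\cdots x^-_{i_k}(t_k)\prod_{l\le k}\alpha_{i_l}^\vee(\zeta_l)\;\nu_k .$$
This agrees with (7.1) and proves (1).

(2) The element $\nu_k$ is a regular function of $(\nu_{k-1},\zeta_k)\in N\times\mathbb C^*$, and $\nu_1=x_{i_1}(-1/\zeta_1)$. So $z_k-\zeta_k$ is a polynomial in $1/\zeta_1$. Its value at $1/\zeta_1=0$ is the corresponding function for the word $(i_2,\dots,i_n)$. The first claim follows by induction.

Moreover, $z_k-\zeta_k$ involves only $\zeta_1,\dots,\zeta_{k-1}$. So $z^c$ has leading monomial $\zeta^c$ in the lexicographic order with $\zeta_n>\dots>\zeta_1$. This gives the second claim.

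(3) With $i=i_k$, we have $A_k=z_kA_{k^-}+\Delta_i(g_{k-1}\bar s_i)$. By induction, at a general point of $\{A_{k^-}=0\}$ the minors $\Delta_j(g_{k-1})$ with $j\ne i$ are nonzero. There $g_{k-1}\in B_-s_iB$, so $\Delta_i(g_{k-1}\bar s_i)\ne0$. Thus $A_k$ is linear in $z_k$ with coprime coefficients, while the earlier $A_l$ do not involve $z_k$. ∎

Let $U=\{g_n\in B_-B\}\subset\mathbb C^n$. We use the following theorem of Shen and Weng ([SW, Theorem 1.1 and §4]; see [CGGLSS] for these coordinates):

> $\mathcal O(U)$ is the upper cluster algebra with initial cluster $(A_k)$ and $\eta_k=t_{k^+}/t_k$. The last position of each letter is frozen. This seed has a reddening sequence.

The $\eta_k$ are multiplicatively independent, so (C1) holds.

### 7.2. The dual torus

Let $y_k$ be the coordinates dual to the $\zeta_k$, so that $Y_k=y_k/y_{k^+}$. Apply §7.1 to the simply connected cover of $\check G$, using the reversed word and the opposite pinning $x_i(c)\leftrightarrow x_i^-(-c)$. Keep the original indices. This gives coordinates $\check z_k,\check\zeta_k,\check A_k$ and products
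$$\check g_k=\bar s_{i_n}x_{i_n}(\check z_n)\cdots\bar s_{i_k}x_{i_k}(\check z_k).$$

Identify the dual torus of $T$ with
$$\mathcal Y=\{\check g_k\in\check N\check B_-\text{ for all }k\}\ \subset\ \check U=\{\check g_1\in\check N\check B_-\}$$
by setting $y_k=\check t_k$. By Lemma 7.1(1),
$$u(y)\,\check g_1\in\check B_-,\qquad\text{where }u(y)=x_{i_1}(y_1)\cdots x_{i_n}(y_n).\tag{7.2}$$

Langlands duality transposes the Cartan matrix, so $y_l=\check\zeta_l^{-1}\prod_{k>l}\check\zeta_k^{-a_{lk}}$. Write $\langle t_k,m\rangle$ for the winding number of $t_k$ along $m\in H_1(T)$. The monomial attached to $m$ is then
$$Y^m=\prod_k\check\zeta_k^{\langle t_k,m\rangle}=\prod_k\check A_k^{\langle t_k/t_{k^-},\,m\rangle}.\tag{7.3}$$
For mutable $k$ we also obtain
$$Y_k=\check\zeta_k^{-1}\check\zeta_{k^+}^{-1}\prod_{k<l<k^+}\check\zeta_l^{-a_{kl}}.\tag{7.4}$$

By (7.3), the mutable variable $\check A_{k^+}$ occurs in $Y^m$ with exponent $\langle b_k,m\rangle$. Its exchange binomial is $1+Y_k$, up to a monomial. So our identification is a cluster ensemble map. It commutes with mutation, and it identifies the charts of $U^\vee$ with the cluster charts of $\check U$.

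### 7.3. Products of flag varieties

Let $X=G/P_1\times\dots\times G/P_h$, and let $w_j$ be the shortest element of $w_0\mathcal W_{P_j}$. Take the concatenation of reduced words for $w_1,\dots,w_h$, with block $j$ ending at position $n_j$. The map
$$\mathbb C^n\to X,\qquad z\mapsto(g_{n_1}P_1,\dots,g_{n_h}P_h)$$
is an open immersion. Indeed, once the earlier blocks are fixed, block $j$ parametrizes a translate of the big cell of $G/P_j$.

For a position $k$ in a block starting at position $l$, put $\beta_k=s_{i_l}\cdots s_{i_{k-1}}\alpha_{i_k}$. Let $S$ be the set of $k$ for which $\beta_k$ is simple, and write $\beta_k=\alpha_{a(k)}$ for $k\in S$.

The Schubert divisors of $G/P_j$ correspond to the elements $s_aw_j<w_j$. Each of these elements is obtained by deleting the letter at the position $k\in S$ of block $j$ with $a(k)=a$. So $X\setminus\mathbb C^n$ has one component $D_k'$ for each $k\in S$.

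By Lemma 7.1(1), the map $T\to X$ extends across $\{t_k=0\}$. There it becomes the map for the word with position $k$ deleted, whose image is dense in $D_k'$. Hence
$$\operatorname{ord}_{D_k'}=\operatorname{ord}_{t_k},\tag{7.5}$$
and $\Omega=\pm\bigwedge d\log t_l$ has a pole along $D_k'$.

The remaining components of $X\setminus U$ are the closures $D_i$ of the sets $\{\Delta_i(g_n)=0\}$. The form $\Omega=dz/\prod_i\Delta_i(g_n)$ has a pole along these too. So $X$ is a cluster Fano manifold.

Write $\tau_i$ and $\tau_k'$ for the variables of $D_i$ and $D_k'$.

**Proposition 7.2.** *The torus of the initial seed has potential*
$$W=\sum_{k=1}^n\tau_{i_k}y_k+\sum_{k\in S}\tau_k'\,\check z_k .$$

*Proof.* Choose $R_1\ll R_2\ll\dots\ll R_n$. Recall that $z_k-\zeta_k$ depends only on earlier variables, and that $\eta_k$ is $\zeta_{k^+}^{-1}$ times a monomial in earlier variables. So the product torus $\{|z_k|=R_k\}$ belongs to the family (3.1).

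Its Maslov index two disks that miss every $D_k'$ lie in $\mathbb C^n$. They are the coordinate disks, and each counts $+1$ [CO]. The $k$-th has boundary monomial $y_k$ and meets $D_{i_k}$. This gives the first sum.

Now fix $k\in S$, and let $W'$ be the coefficient of $\tau'_k$. We first show that $W'$ is a polynomial in $\check z$. By Lemma 7.1(3), it suffices to show that $W'$ has no pole along any $\{\check A_l=0\}$.

If $\check A_l$ is mutable, then $l=j^+$ for some $j$. By the exchange relation, $(1+Y_j)/\check A_l$ is regular at the generic point of $\{\check A_l=0\}$. Corollary 5.1 and (7.3) then show that $W'$ is regular there.

If $\check A_l$ is frozen, then $l$ is the first position of a letter $i$. The function $f=\sum_{i_j=i}t_j$ is the $i$-th character of the $N_-$-part of $g_n$, so it is regular on $U$. It equals $t_l(1+\eta_l+\eta_l\eta_{l^+}+\cdots)$, so it is pointed at $t_l$. By (7.5), it has no pole along $D_k'$. Lemma 4.1(1) now gives $\langle t_l,m\rangle\ge0$ for every exponent $m$ of $W'$. By (7.3), $W'$ contains no negative power of $\check A_l$.

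Thus $W'-\check z_k$ is a polynomial in $\check z$. By Lemma 4.1(2), (7.3) and (7.5), $W'$ equals $\check\zeta_k$ times a polynomial in the mutable $Y_j$ with constant term $1$.

By (7.4), a nonconstant monomial in these $Y_j$ has at least two negative $\check\zeta$-exponents: one at the smallest $j$ that occurs, and one at the largest $j^+$. At least one stays negative after multiplication by $\check\zeta_k$. By the first claim of Lemma 7.1(2), every monomial of $W'-\check z_k$ therefore has a negative exponent. By the second claim, $W'=\check z_k$. ∎

Put $\check N(w)=\check N\cap w\check N_-w^{-1}$. Moving the $\bar s_i$ to the left within each block gives
$$\check g_1=\overline{w_h^{-1}}\,\xi_h\cdots\overline{w_1^{-1}}\,\xi_1,\qquad\xi_j\in\check N(w_j).$$
Here $\xi_j$ is a product of one element from each root subgroup $\beta_k^\vee$ of the block. So the $\check z_k$ of block $j$ are coordinates on $\check N(w_j)$.

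The lifts satisfy $\bar vx_a(c)\bar v^{-1}=x_i(c)$ whenever $v\alpha_a=\alpha_i$. Hence
$$\check z_k=\chi_{a(k)}(\xi_j)\qquad\text{for }k\in S\text{ in block }j,\tag{7.6}$$
and all the other $\chi_a(\xi_j)$ vanish.

### 7.4. Proof of Theorem B

Take one block. Each $p\in Z_P(q)$ is uniquely of the form $u\,q\,\overline{w^{-1}}u'$ with $u\in\check N$ and $u'\in\check N(w)$. Moreover, $u'$ determines $u$.

Put $h=w(q)$ and $\xi=hu'h^{-1}$. Then $p=u\,\check g_1h$ with $\check g_1=\overline{w^{-1}}\xi$. This identifies $Z_P(q)$ with $\check U$. By (7.2), $u=u(y)$ on $\mathcal Y$.

Since $q$ is $\mathcal W_P$-invariant,
$$\alpha_a^\vee(h)^{-1}=(-w^{-1}\alpha_a^\vee)(q)=q_{a^*}.\tag{7.7}$$
By (7.6), it follows that
$$F_P=\sum_k y_k+\sum_{k\in S}q_{a(k)^*}\check z_k .$$
The divisor $D_k'$ has class $\omega_{a(k)^*}$. So this is the potential of Proposition 7.2 with $\tau_i=1$, twisted by $q$. The statement for other seeds follows from Theorem A(1) and §7.2.

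For the formula with minors, let $e$ be a highest weight vector of weight $\check\omega_a$. Since $u\overline{w^{-1}}\xi\in\check B_-$, the coefficient of $e$ in $u\overline{w^{-1}}\xi\bar s_ae$ is zero. Now substitute
$$\xi\bar s_ae=\bar s_ae+\chi_a(\xi)e,\qquad\overline{w^{-1}}\bar s_ae=-\overline{w^{-1}s_a}\,e,$$
and solve for $\chi_a(\xi)$.

It remains to find optimized seeds; this is needed only to apply A(2) and A(3) in non-simply-laced types. By Corollary 5.1, a seed in which $W_a$ is a monomial is optimized for $D_a$.

The coordinates $\check z_k$ are cluster monomials ([CGGLSS, §5], [Qi]), which handles the $D_k'$. For $D_i$, let $k_1<\dots<k_d$ be the positions of the letter $i$. Then
$$\textstyle\sum_jy_{k_j}=Y_{k_d}\big(1+Y_{k_{d-1}}(\cdots(1+Y_{k_1}))\big).$$
For $l>j$, the entry $b_{k_lk_j}$ is $-1$ if $l=j+1$ and $0$ otherwise. So mutating at $k_1,\dots,k_{d-1}$ in turn removes the innermost bracket each time, and leaves a monomial. ∎

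## 8. Proof of Theorem C

We use two further known results.

**(M1)** [Ri, Ch] For every $q$, the Jacobian ring of $F_P$ on $Z_P(q)$ is isomorphic to $QH^*(G/P)$ at $q$. In particular, the critical points are isolated, and their Milnor numbers sum to $\dim H^*(G/P)$.

**(M2)** [Sm, Theorems A and C] Let $L$ be a monotone torus in a closed, simply connected monotone manifold $X$. Each isolated critical point $p$ of $W_L$ determines a local factor of $QH^*(X)$, isomorphic to the local Jacobian ring at $p$. Distinct points give distinct factors. The object $(L,p)$ split-generates the corresponding summand of the Fukaya category. That summand is the category of matrix factorizations of $W_L-W_L(p)$ over the completed local ring at $p$.

We use (M2) with a B-field, as indicated in [Sm, §1.1]. A local system is then replaced by an extension of the B-field to $H_2(X,L)$. This only changes the multiplicative weights attached to curves.

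Let $X=G/P\times G/B$. Apply §7.3 with blocks $w_1=w$ and $w_2=w_0$, and let $L$ be the torus of the initial seed. We will show that its chart $\mathcal Y$ contains every critical point of $F_P+F_B$.

**Step 1: the potential is $F_P+F_B$.** We multiply points of the two mirrors, as in the product of geometric crystals [BK]. Write
$$p_1=u_1\,q\,\overline{w^{-1}}\,u_1'\in Z_P(q),\qquad p_2=u_2\,q'\,\bar w_0\,u_2'\in Z_B(q'),$$
with $u_1'\in\check N(w)$. Put
$$h_2=w_0(q'),\qquad h_1=w(h_2q),\qquad\xi_1=h_1u_1'h_1^{-1},\qquad\xi_2=h_2u_2'u_1h_2^{-1}.$$

The element $\xi_1$ determines $p_1$, and then $\xi_2$ determines $p_2$. So this defines an open immersion
$$\iota:Z_P(q)\times Z_B(q')\to\check N(w)\times\check N=\mathbb C^n .$$

With $\check g_1=\bar w_0\xi_2\overline{w^{-1}}\xi_1$, we have $p_2p_1=u_2\check g_1h_1$. So $u_2\check g_1\in\check B_-$, and $u_2=u(y)$ on $\mathcal Y$. Moreover,
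$$F_P(p_1)+F_B(p_2)=\chi(u_2)+\chi(u_2'u_1)+\chi(u_1').$$
By (7.6), this is the potential of Proposition 7.2 with $\tau_i=1$ and with $\tau_k'=\alpha^\vee_{a(k)}(h_j)^{-1}$ for $k$ in block $j$.

**Step 2: these weights give the B-field $(q,q')$.** For a valuation $v$, put $\mu_l=\sum_{j\le l}v(\zeta_j)\alpha^\vee_{i_j}$. By (7.1),
$$\mu_l=s_{i_l}\mu_{l-1}-v(t_l)\alpha^\vee_{i_l}.$$
For $v=\operatorname{ord}_{D_k'}$, equation (7.5) then gives
$$\sum_iv(\Delta_i(g_n))\,\alpha_i^\vee=\mu_n=s_{i_n}\cdots s_{i_k}\alpha_{i_k}^\vee .$$
This equals $w_0w^{-1}\alpha^\vee_{a(k)}$ in block 1, and $w_0\alpha_{a(k)}^\vee$ in block 2.

For $\beta\in H_2(X)$, define characters of $\check T$ by
$$d_0=\sum_i(\beta\cdot D_i)\alpha_i^\vee,\qquad d_j=\sum_{k\in S\text{ in block }j}(\beta\cdot D_k')\alpha_{a(k)}^\vee .$$
Since $\beta\cdot\operatorname{div}\Delta_i(g_n)=0$, we get $d_0+w_0w^{-1}d_1+w_0d_2=0$. The weight of $\beta$ is therefore
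$$d_1(h_1)^{-1}d_2(h_2)^{-1}=(-w^{-1}d_1)(q)\cdot d_0(q').$$

The $D_k'$ of block 1 are pulled back from $G/P$, with classes $\omega_{a(k)^*}$. The $D_i$ are pulled back from $G/B$, with classes $\omega_i$. By (7.7), this weight is the value of $(q,q')$ on $\beta$.

**Step 3: when a point lies in the chart.** Let $O=\check N\check B_-/\check B_-$ be the open cell. By definition, $\iota(p_1,p_2)\in\mathcal Y$ if and only if all the flags $\check g_k\check B_-$ lie in $O$.

These flags form two reduced galleries, one from $\check B_-$ to $\bar w_0\xi_2\check B_-$, and one from there to $\check g_1\check B_-$. Put $\gamma=u_2^{-1}p_2=q'\bar w_0u_2'$. The three endpoints are
$$\gamma\,\bar w_0\check B_-,\qquad\gamma\,u_1\check B_-,\qquad\gamma\,\check B_- .$$

A reduced gallery of a given type is determined by its endpoints. So our flags form the set $\gamma\,\Phi(p_1)$, where $\Phi(p_1)$ is a finite set of flags *depending only on $p_1$*. Since $u_2$ preserves $O$,
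$$\iota(p_1,p_2)\in\mathcal Y\iff p_2\,\Phi(p_1)\subset O.\tag{8.1}$$

**Step 4: critical points of $F_B$ centralize a principal nilpotent.** This fact is due to Rietsch; we recall the argument.

The double coset $\check Nq'\bar w_0\check N$ is transverse to $\check B_-$. At a critical point $p_2$, the differential of $\chi(u)+\chi(u')$ therefore extends to a covector on $\check G$ that vanishes on $T_{p_2}\check B_-$. Its left and right translates to the identity both vanish on $\check{\mathfrak b}_-$, and both restrict to $d\chi$ on $\check{\mathfrak n}$. So they are equal.

Via the Killing form, $p_2$ thus centralizes a fixed element $f=\sum f_i$, where each $f_i$ is a nonzero negative simple root vector. Since $\check G$ is adjoint, the centralizer $\mathcal C$ of $f$ is connected, of dimension $r=\operatorname{rank}G$.

**Step 5: a general element of $\mathcal C$ moves any given flag into $O$.** This argument is familiar from the theory of opers. Let $E$ be a flag. For general $t$, the curve $\exp(tf)E$ lies in a single orbit $\check Bv\check B_-/\check B_-$, and is tangent to it. At a point $b\bar v\check B_-$ with $b\in\check B$, tangency means
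$$\operatorname{Ad}_{b^{-1}}f\in\check{\mathfrak b}+\operatorname{Ad}_{\bar v}\check{\mathfrak b}_- .$$
The left side has a nonzero component in every negative simple root space. So $v^{-1}$ keeps all simple roots positive, and $v=1$. Hence $\{c\in\mathcal C:cE\notin O\}$ is a proper closed subset of $\mathcal C$.

**Step 6: conclusion.** By (M1), $F_P$ has finitely many critical points $p_1$. By Step 5, the elements $c\in\mathcal C$ with $c\,\Phi(p_1)\not\subset O$ for one of these $p_1$ form a subvariety of dimension less than $r$. It meets $\check Nq'\bar w_0\check N$ only for $q'$ in a proper subvariety of $\check T$. Choose $q'$ outside that subvariety.

By Step 4 and (8.1), every critical point of $F_P+F_B$ lies in $\mathcal Y$. By Steps 1 and 2, these are isolated critical points of the twisted potential $W_L$, with the same germs. By (M1), their Milnor numbers sum to
$$\dim H^*(G/P)\cdot\dim H^*(G/B)=\dim QH^*(X).$$

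The factors supplied by (M2) therefore exhaust $QH^*(X)$. So the objects $(L,p)$ split-generate. Moreover, $\mathcal F_\lambda$ is the direct sum of the completed local matrix factorization categories at the critical points of value $\lambda$. For isolated singularities, this sum is the split-closed global matrix factorization category [Or, Dy]. ∎

**Example.** For $\mathbb P^1\times\mathbb P^1$ the word is $(1,1)$, and
$$W_L=\frac{q'}{y_2}+(y_1+y_2)\Big(1+\frac{q\,y_2}{q'y_1}\Big).$$
It has four critical points exactly when $q'\ne q$, with values $\pm2\sqrt q\pm2\sqrt{q'}$. So the genericity of $q'$ cannot be dropped for this torus.

## References

[Au] D. Auroux, *Mirror symmetry and T-duality in the complement of an anticanonical divisor*, J. Gökova Geom. Topol. 1 (2007).

[BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Cluster algebras III*, Duke Math. J. 126 (2005).

[BK] A. Berenstein, D. Kazhdan, *Geometric and unipotent crystals II*, Contemp. Math. 433 (2007).

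[Ca1] M. Castronovo, *Fukaya category of Grassmannians: rectangles*, Adv. Math. 372 (2020).

[Ca2] M. Castronovo, *Exotic Lagrangian tori in Grassmannians*, arXiv:1910.10888.

[CGGLSS] R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen, J. Simental, *Cluster structures on braid varieties*, J. Amer. Math. Soc. 38 (2025).

[Ch] C. H. Chow, *The $D_\hbar$-module mirror conjecture for flag varieties*, arXiv:2311.15523.

[CKKP] Y. Cho, M. Kim, Y. Kim, E. Park, *Cluster algebras and monotone Lagrangian tori*, arXiv:2401.00252. See also arXiv:2606.08570 for partial flag varieties.

[CKLP] Y. Cho, Y. Kim, E. Lee, K.-D. Park, *Small toric resolutions of toric varieties of string polytopes with small indices*, Commun. Contemp. Math. 25 (2023).

[CMMM] M.-W. Cheung, T. Magee, T. Mandel, G. Muller, *Valuative independence and cluster theta reciprocity*, arXiv:2505.09585.

[CO] C.-H. Cho, Y.-G. Oh, *Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds*, Asian J. Math. 10 (2006).

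[Dy] T. Dyckerhoff, *Compact generators in categories of matrix factorizations*, Duke Math. J. 159 (2011).

[GHK] M. Gross, P. Hacking, S. Keel, *Birational geometry of cluster algebras*, Algebr. Geom. 2 (2015).

[GHKK] M. Gross, P. Hacking, S. Keel, M. Kontsevich, *Canonical bases for cluster algebras*, J. Amer. Math. Soc. 31 (2018).

[Jo] S. Johnston, *Quantum periods, toric degenerations and intrinsic mirror symmetry*, arXiv:2501.01408.

[K1] Y. Kim, *Disk potential functions for quadrics*, J. Fixed Point Theory Appl. 25 (2023).

[K2] Y. Kim, *Holomorphic disks and GIT quotients*, arXiv:2605.17298.

[K3] Y. Kim, *Lifting holomorphic disks from flag varieties to basic affine spaces*, arXiv:2608.15571.

[Ko] B. Kostant, *Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$*, Selecta Math. 2 (1996).

[KY] S. Keel, T. Y. Yu, *The Frobenius structure theorem for affine log Calabi–Yau varieties containing a torus*, Ann. of Math. 198 (2023).

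[LT] T. Lam, N. Templier, *The mirror conjecture for minuscule flag varieties*, arXiv:1705.00758.

[NNU] T. Nishinou, Y. Nohara, K. Ueda, *Toric degenerations of Gelfand–Cetlin systems and potential functions*, Adv. Math. 224 (2010).

[NU] Y. Nohara, K. Ueda, *Potential functions on Grassmannians of planes and cluster transformations*, J. Symplectic Geom. 18 (2020).

[Oh] Y.-G. Oh, *Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I*, Comm. Pure Appl. Math. 46 (1993); addendum, 48 (1995).

[Or] D. Orlov, *Formal completions and idempotent completions of triangulated categories of singularities*, Adv. Math. 226 (2011).

[PT] J. Pascaleff, D. Tonkonog, *The wall-crossing formula and Lagrangian mutations*, Adv. Math. 361 (2020).

[Qi] F. Qin, *Analogs of the dual canonical bases for cluster algebras from Lie theory*, arXiv:2407.02480.

[Ri] K. Rietsch, *A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$*, Adv. Math. 217 (2008).

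[Se] P. Seidel, *Lectures on categorical dynamics and symplectic topology*, MIT lecture notes (2013).

[Sh] N. Sheridan, *On the Fukaya category of a Fano hypersurface in projective space*, Publ. Math. IHÉS 124 (2016).

[Sm] J. Smith, *Quantum cohomology and Fukaya summands from monotone Lagrangian tori*, arXiv:2409.07922.

[SW] L. Shen, D. Weng, *Cluster structures on double Bott–Samelson cells*, Forum Math. Sigma 9 (2021).

[VW] S. Venugopalan, C. Woodward, *Tropical disk potential for almost toric manifolds*, arXiv:2604.03161.

[WN] D. Witt Nyström, *Okounkov bodies and the Kähler geometry of projective manifolds*, arXiv:1510.00510.
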